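\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}~}
\newcommand{\pf}[1]{\par\medskip\noindent{\sl #1}~}
\newcommand{\QED}{\hfill Q.E.D.\par}

\begin{document}
\title{Exponents of Strong Approximation on Homogeneous Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be a simply connected semisimple group over $\Q$, acting linearly on affine space, and let $X\simeq G/H$ be the orbit of an integral point $z_0$. Given a residue class $x$ on $X$ modulo $q$, consider the system
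\begin{equation}\label{lift}
z\equiv x \pmod q,\qquad \|z\|\le q^{\kappa},\qquad z\in G(\Z)z_0 .
\end{equation}
Its counterpart for a real point $x$, a prime $p$ and a small $r>0$ is
\begin{equation}\label{appr}
\|z-x\|\le r,\qquad \|z\|_p\le r^{-\kappa},\qquad z\in G(\Z[1/p])z_0 .
\end{equation}
In both cases one asks how large $\kappa$ must be for the system to be solvable for almost all $x$. If $d=\dim X$ and there are $T^{a+o(1)}$ available points of size at most $T$, then the box principle gives $\kappa\ge d/a$.

The study of \eqref{appr} on homogeneous varieties is due to Ghosh, Gorodnik and Nevo ([GGN 1], [GGN 2]). They bounded $\kappa$ from above in terms of the automorphic spectrum of $G$. Their bound meets $d/a$ in certain tempered cases, such as the spheres of dimension $2$ and $3$, and they left the exact value open in general. For $X=\SL_n$ their two bounds differ by a factor of at least $n-1$. For the related problem on $\SL_n(\R)/{\rm SO}_n(\R)$, density estimates for automorphic forms have been used in place of temperedness (cf. [JK 1], [AJ]). System \eqref{lift} is the problem of optimal lifting. Sarnak [Sa] found the exponent $3/2$ for $X=\SL_2$, and the exponent $1+1/n$ for $X=\SL_n$ and squarefree $q$ follows from [AB] and [JK 2]. See [GK] for its relation to density hypotheses.

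In this paper we determine the exponent of both problems when $H$ is connected, lies in no proper parabolic $\Q$-subgroup, and has a multiplicity free isotropy representation (cf. Theorems 1, 2, 3). The last condition holds for all symmetric varieties and all semisimple conjugacy classes. The exponent is a rational number, obtained by applying the box principle to all the quotients $G/L$, $L\supset H$, at once. It equals $d/a$ when $H$ is maximal (Theorem 4), but can be larger in general (Remark 4). For matrices with any given irreducible characteristic polynomial, the exponent in \eqref{lift} is $2$ (Theorem 5).

The only automorphic input is a spectral gap. The main input is Vojta's height inequality, conjectured in [V] and proved in the recent preprint [OAI]. We quote it as Theorem A and have not checked its proof. A reader who prefers not to rely on [OAI] should regard our upper bounds for $\kappa$ as conditional on Vojta's conjecture. The lower bounds in Theorems 1--3 do not use it.

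\section{Notation and the main results}

Fix a place $w$ of $\Q$ and put $S=\{\infty,w\}$. Let $O_S=\Z$ if $w=\infty$, and $O_S=\Z[1/p]$ if $w=p$. We write $\|\ \|_v$ for the maximum norm at a place $v$.

Let $G\subset\SL_N$ be a connected, simply connected semisimple $\Q$-group whose $\Q$-simple factors are all isotropic over $\Q_w$. Put $\Gamma=G\cap\SL_N(O_S)$ and $G_S=\prod_{v\in S}G(\Q_v)$. Let $z_0\in O_S^N$ have stabilizer $H$ and orbit $X$, with $d=\dim X\ge1$. Denote the Lie algebras over $\Q$ by $\g$ and $\h$. We assume throughout that

\smallskip
(a) $H$ is connected and lies in no proper parabolic $\Q$-subgroup of $G$;

(b) no irreducible $\Q$-representation of $H$ occurs twice in $\g/\h$.
\smallskip

\noindent Condition (a) is the non-divergence condition of [EMS 2]. It implies that $X$ is closed (cf. [Ke]), and that every connected $\Q$-subgroup $L\supset H$ is reductive and has no non-trivial $\Q$-character.

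By (b), the set $\mathcal W$ of $H$-stable subspaces $\h\subset W\subset\g$ is finite. For $W\in\mathcal W$ put $d_W=\dim\g/W$. A generator of $\bigwedge^{d_W}(\g/W)^*$ is fixed by $H$, so it defines a $G$-invariant $d_W$-form $\omega_W$ on $X$. We take $\omega_\g=1$. Let $\mathcal L$ be the finite set of connected $\Q$-subgroups $L$ with $H\subset L\ne G$. If $W$ is the Lie algebra of $L$, we also write $d_L$ and $\omega_L$. Thus $\omega_L$ is the pull-back of the invariant volume form on $G/L$.

\bigskip
By equivariant resolution of the closure of $X$ in ${\mathbf P}^N$, we get a smooth projective $G$-variety $\bar X\supset X$ such that $D=\bar X-X$ has simple normal crossings. Let $b\in\bar X(\Q_w)$. Choose \'etale coordinates $t_1,\dots,t_d\in\Q(X)$ on an affine neighbourhood of $b$ in which $D$ is given by $t_1\cdots t_k=0$, where $t_1(b)=\dots=t_k(b)=0$. A {\sl chart} at $b$ is a sufficiently small compact polydisc around $b$ in these coordinates. On a chart
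\begin{equation}\label{size}
\max(1,\|x\|_w)\asymp\prod_{i\le k}|t_i(x)|_w^{-n_i}
\end{equation}
with integers $n_i\ge1$, the multiplicities of the hyperplane at infinity.

Every regular function $f\neq0$ on $X$ has an expansion
\[ f=\sum_{\alpha\in\Z^k} f_\alpha(t_{k+1},\dots,t_d)\,t_1^{\alpha_1}\cdots t_k^{\alpha_k}\]
on the chart, with $\alpha$ bounded below. For $\beta\in\R_{\ge0}^k$ let $\nu_\beta(f)$ be the least value of $\alpha\cdot\beta$ with $f_\alpha\ne0$. We write a differential form $\omega$ in terms of the $dt_i/t_i$ $(i\le k)$ and $dt_j$ $(j>k)$, and let $\nu_\beta(\omega)$ be the minimum of $\nu_\beta$ over its coefficients. This is a minimum of finitely many integral linear forms in $\beta$, since only the minimal exponents $\alpha$ matter.

Put $X_0=G(\Q_w)z_0$. Cover the closure of $X_0$ in $\bar X(\Q_w)$ by finitely many charts centred at points of this closure, and define
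\begin{equation}\label{sigma}
\sigma=\max_{\rm charts}\ \ \max_{\beta\ge0,\ \sum n_i\beta_i\le1}\ \ \min_{L\in\mathcal L}\ \frac{-\nu_\beta(\omega_L)}{d_L},\qquad \kappa=\frac1\sigma .
\end{equation}
The number $\sigma$ is rational and is attained at a rational $\beta$. We shall see that $\sigma>0$. The theorems below show that it does not depend on the choices made.

\head{Theorem 1.}{\sl Let $w=\infty$ and $\epsilon>0$. There is $\eta>0$ with the following property for all large $q$. Among the residue classes modulo $q$ which meet $\Gamma z_0$, all but a proportion $q^{-\eta}$ contain a point $z\in\Gamma z_0$ with $\|z\|_\infty\le q^{\kappa+\epsilon}$, and at most a proportion $q^{-\eta}$ contain one with $\|z\|_\infty\le q^{\kappa-\epsilon}$.}

\head{Theorem 2.}{\sl Let $w=p$. For almost every $x\in G(\R)z_0$,
\[\min\{\|z\|_p:\ z\in\Gamma z_0,\ \|z-x\|_\infty\le r\}=r^{-\kappa+o(1)}\qquad\mbox{as } r\to0 .\]}

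\head{Remark 1.}The set $X(\Z[1/p])$ is a finite union of $\Gamma$-orbits. If their stabilizers satisfy (a) and (b), Theorem 2 therefore gives the exponent of [GGN 2] at almost every point of the closure of $X(\Z[1/p])$ in $X(\R)$.

\bigskip
Both theorems are special cases of one statement. Let $K$ be the product of the groups $G\cap\SL_N(\Z_\ell)$ over the primes $\ell\notin S$. Put $G'=K$ if $w=\infty$, and $G'=G(\R)\times K$ if $w=p$. Let $q$ be a positive integer with no prime factor in $S$, and let $r>0$; if $w=\infty$ we always take $r=1$. Put
\[Q=q/r .\]
Two points are {\sl $(q,r)$-close} if they are congruent modulo $q$ and, when $w=p$, their real components are at distance at most $r$. Fix a compact set $\mathcal C\subset G'$ of positive Haar measure. Let $m(T;q,r)$ be the measure of the set of $g\in\mathcal C$ such that $gz_0$ is $(q,r)$-close to some $z\in\Gamma z_0$ with $\|z\|_w\le T$.

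\head{Theorem 3.}{\sl For every $\epsilon>0$ there is $\eta>0$ such that, uniformly in $q$ and $r\le1$,
\begin{equation}\label{cover}
m(Q^{\kappa+\epsilon};q,r)=\vol(\mathcal C)+O(Q^{-\eta})
\end{equation}
and
\begin{equation}\label{nocover}
m(Q^{\kappa-\epsilon};q,r)=O(Q^{-\eta}).
\end{equation}}

Theorem 1 is the case $\mathcal C=K$, because $\Gamma$ is dense in $K$ by strong approximation. For Theorem 2, take $q=1$, $r=2^{-j}$ and apply the Borel--Cantelli lemma. We refer to [PR] for the approximation theorems and for reduction theory.

\section{Auxiliary results}

We use the following conventions. Norms over $\R$ on the spaces below are Euclidean, and norms over $\Q_p$ are ultrametric with non-zero values in $p^{\Z}$. Let $M$ be an $O_S$-lattice in a $\Q$-space $E$ which has a norm $|\ |_v$ for each $v\in S$. The {\sl length} of $\xi\in M$ is $\prod_{v\in S}|\xi|_v$. For a subspace $W\subset E$, the {\sl covolume} $\cov(W)$ is the length of the exterior product of a basis of $M\cap W$. If $w=p$, the successive minima and covolumes so defined are those of the Euclidean $\Z$-lattice $\{\xi\in M:|\xi|_p\le1\}$. Hence Minkowski's theorems apply in both cases, and
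\begin{equation}\label{submod}
\cov(W\cap W')\cov(W+W')\le\cov(W)\cov(W').
\end{equation}

\head{Theorem A.}([OAI, Theorem A]) {\sl Let $V$ be a smooth, geometrically irreducible projective variety over $\Q$, with canonical class $K_V$. Let $\Delta$ be a simple normal crossings divisor, $A$ an ample divisor and $\epsilon>0$. Then, for $P\in V(\Q)$ outside a proper closed subset,
\[ m_S(\Delta,P)+h_{K_V}(P)\le\epsilon h_A(P)+O(1).\]}

Here $m_S$ is the sum of the local heights over $S$. The result of [OAI] is the stronger inequality with truncated counting function. We deduce from Theorem A that many congruent integral points force a short integral tangent vector. The idea of deriving repulsion between points from Vojta's inequality is due to McKinnon [McK]. Tangent lattices of rational points were studied by Peyre [Pe], and short vectors in related lattices occur in [Pa]. In [TTT], tangent lattices are combined with Theorem A to study Manin's conjecture.

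Let $Z\subset\A^n$ be a closed subvariety, $\phi$ a polynomial map and $f_1,\dots,f_e$ polynomials, all over $\Q$. For $y\in Z(O_S)$ at which no $f_j$ vanishes, put
\[\lambda(y)=\inf_\zeta\ \|\zeta\|^*\max_j\left|\frac{d_yf_j(\zeta)}{f_j(y)}\right|_w .\]
Here $\zeta$ runs through the non-zero vectors of $T_yZ\cap O_S^n$ with $d_y\phi(\zeta)=0$. We set $\|\zeta\|^*=1$ if $w=\infty$, and $\|\zeta\|^*=\|\zeta\|_\infty$ if $w=p$.

\head{Lemma 1.}{\sl Let $\delta,C>0$, $T\ge2$ and $q\le T^C$. Let $\mathcal B$ be a set of pairwise $(q,r)$-close points $y$ as above, lying in one fibre of $\phi$. Suppose that $\|y\|_v\le T^C$ for $v\in S$ and that $\lambda(y)\ge T^\delta/Q$ for all $y\in\mathcal B$. Then $\#\mathcal B$ is bounded independently of $T,q,r$.}

\pf{Proof.}Suppose that there is a sequence of such sets with $\#\mathcal B\to\infty$. Then $T\to\infty$. Fix $m>n+1$ with
\begin{equation}\label{mlarge}
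\frac{1+2C(n+1)}{m-n-1}<\frac\delta2 .
\end{equation}
In each $\mathcal B$ choose points $u,y_1,\dots,y_m$, write $y_i=u+qx_i$, and form the $S$-integral point
\[P=(q,u,x_1,\dots,x_m).\]
Its logarithmic height is $O(\log T)$.

Along a subsequence, the number of values which some fixed coordinate takes on $\mathcal B$ tends to infinity. We can thus choose the $y_i$ so that no non-zero rational polynomial in the corresponding coordinates of $x_1,\dots,x_m$ vanishes infinitely often. Pass to an infinite subsequence whose Zariski closure $V_0$ is minimal. Then $V_0$ is geometrically irreducible, $\dim V_0\ge m$, and every proper closed subset contains only finitely many of the $P$.

Let $\mathcal F$ consist of the functions $f_j(u+qx_i)$ and of those coordinates which are not identically zero on $V_0$. Take a resolution $V$ of the projective closure of $V_0$, with a simple normal crossings divisor $\Delta$ containing the points at infinity and the zeros of all $F\in\mathcal F$. We may assume that each $P$ lies outside $\Delta$, in the open set where $V$ and $V_0$ agree. For $v\in S$ fix a continuous norm $|\ |_v$ on the bundle $T_V(-\log\Delta)$ over $V(\Q_v)$. Each $dF/F$ is a logarithmic form, so
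\begin{equation}\label{logder}
|dF(\xi)|_v\ll|F(P)|_v\,|\xi|_v\qquad(F\in\mathcal F,\ \xi\in T_PV).
\end{equation}

Let $M$ be the lattice of vectors in $T_PV_0$ with coordinates in $O_S$, and $\tau$ the exterior product of a basis of $M$. For an adelic metric $|\ |'_v$ on $-K_V$ we have $h_{K_V}(P)=\sum_v\log|\tau|'_v+O(1)$. The top-degree products of differentials of coordinates are regular over $V_0$. Moreover $P$ is integral and $\tau$ is primitive at every $\ell\notin S$. Hence $|\tau|'_\ell\ge c_\ell$, with fixed constants $c_\ell>0$ of which almost all equal $1$. For $v\in S$, the difference $\log|\tau|_v-\log|\tau|'_v$ is a local height for $\Delta$. By Theorem A, with $\epsilon$ small enough,
\[\sum_{v\in S}\log|\tau|_v\le m_S(\Delta,P)+h_{K_V}(P)+O(1)\le\log T+O(1).\]

Let $M'\subset M$ be the common kernel of the $n+1$ forms given by $dq$ and $du$. Its rank is at least $m-n-1$. Contracting $\tau$ with a maximal independent set of these forms gives a non-zero element of the top exterior power of $M'$. By \eqref{logder}, $M'$ has covolume $\ll T^{1+2C(n+1)}$. By Minkowski's theorem and \eqref{mlarge}, it contains a vector $\xi\ne0$ of length $\ll T^{\delta/2}$.

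For some $i$ the vector $\zeta=dx_i(\xi)\in O_S^n$ is non-zero, and $dy_i(\xi)=q\zeta$. The relations $y_i\in Z$ and $\phi(y_i)=\phi(u)$ hold on $V_0$, so $\zeta\in T_{y_i}Z$ and $d\phi(\zeta)=0$. By \eqref{logder},
\[|df_j(\zeta)/f_j(y_i)|_w\ll|\xi|_w/|q|_w .\]
If $w=p$, then $|q|_w=1$ and $\|\zeta\|_\infty\ll\|x_i\|_\infty|\xi|_\infty\le|\xi|_\infty/Q$. In either case $\lambda(y_i)\ll T^{\delta/2}/Q$, which is impossible for large $T$.\QED

\bigskip
We next recall the non-divergence theorem of Kleinbock and Margulis [KM], extended to $\Q_p$ in [KT]. The statement below is [Kl, Theorem 2.1], combined with the fact that polynomials are $(C,\alpha)$-good.

\head{Theorem B.}{\sl Let $B\subset\Q_w^k$ be a ball, and $\mathcal P$ a partially ordered set whose chains have at most $n$ elements. For $W\in\mathcal P$ let $\psi_W$ be a continuous function on $3^nB$ which agrees, within a factor $C$, with the maximum norm of a polynomial map of degree at most $C$. Suppose that $\sup_B\psi_W\ge1$ for all $W$, and that for each $t$ only finitely many $W$ have $\psi_W(t)<1$. Then for $\theta>0$ there is $c=c(w,k,n,C,\theta)>0$ with the following property. For all $t\in B$ outside a set of relative measure $\theta$, there is a chain in $\mathcal P$ such that $c\le\psi_W(t)\le1$ for its members, and $\psi_W(t)\ge1$ for every other $W$ comparable with all its members.}

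\head{Lemma 2.}{\sl There is a probability measure $m_H$ on $H(\Q_w)$, with compact support and bounded density, for which the following holds. Let $E$ be a $\Q$-representation of $H$ of dimension $n\le N^2$, with a fixed $O_S$-lattice and, if $w=p$, a fixed real norm. For $\theta>0$ there is $c>0$ such that, whenever a norm $|\ |$ on $E\otimes\Q_w$ and a number $\rho>0$ satisfy
\[\cov(W)\ge\rho^{\dim W}\quad\mbox{for all $H$-stable } W\subset E,\]
the first minimum for the norm $\xi\mapsto|h\xi|$ is at least $c\rho$ for all $h$ outside a set of $m_H$-measure $\theta$.}

\pf{Proof.}The group $H$ is unirational [B, 18.2]. Take a dominant rational map $t\mapsto h(t)$ from an affine space to $H$, and a ball $B$ such that this map is a submersion near the closure of $3^{N^2}B$. Let $m_H$ be the image of the normalized measure on $B$.

For any subspace $W\subset E$, let $\psi_W(t)$ be $\rho^{-\dim W}$ times its covolume for the norm $|h(t)\,\cdot\,|$, and put $\Psi(W)=\sup_B\psi_W$. After clearing a fixed denominator, we see that $\psi_W$ is comparable to the norm of a polynomial map of bounded degree, uniformly in $W$ and $|\ |$. We claim that $\Psi(W)\gg1$.

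Choose a finite subset $\mathcal H$ of $H(\Q)$ with the same linear span as $H$ in ${\rm End}(E)$. For $\gamma\in\mathcal H$ and $t\in B$, the operator $h(t)\gamma$ on $\bigwedge E$ is a combination, with bounded coefficients, of finitely many fixed $h(t')$, $t'\in B$. Hence $\Psi(\gamma W)\ll\Psi(W)$. Two polynomial maps of bounded degree are both comparable to their suprema at some point of $B$. So \eqref{submod} gives a constant $C_1>1$ with
\[\Psi(W\cap\gamma W)\,\Psi(W+\gamma W)\le C_1\Psi(W)^2\qquad(\gamma\in\mathcal H).\]
As in [EMM], put $\Psi^*(W)=C_1^{e(n-e)}\Psi(W)$, where $e=\dim W$. If $\gamma W\ne W$, then
\[\Psi^*(W\cap\gamma W)\,\Psi^*(W+\gamma W)\le C_1^{-1}\Psi^*(W)^2 .\]
Only finitely many $W$ have $\Psi^*(W)$ below a given bound, so $\Psi^*$ attains its minimum. By the last inequality it does so at an $H$-stable subspace. For such a subspace $\Psi(W)\ge1$ by hypothesis, since $H$ has no characters. This proves the claim.

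After multiplying $\rho$ by a small constant we have $\Psi(W)\ge1$ for all $W$. Apply Theorem B to the non-zero subspaces of $E$. Given a lattice vector $\xi\ne0$, let $W^-$ be the largest member of the chain not containing $\xi$, or $0$ if there is none. Then $W=W^-+\Q\xi$ is comparable with the whole chain. Thus $\psi_W(t)\ge c$ and $\psi_{W^-}(t)\le1$, and so $\xi$ has length at least $c\rho$.\QED

\bigskip
The next statement is Clozel's property $(\tau)$ [Cl], applied to the simple factors of $G$, together with strong approximation. Here ${\mathbb A}$ is the ring of ad\`eles.

\head{Theorem C.}{\sl There is a compactly supported probability measure $\mu$ on $G(\Q_w)$ which acts with norm less than $1$ on the functions of mean zero in $L^2(G(\Q)\backslash G({\mathbb A}))$.}

\bigskip
As in [Sa] and [GK], the gap allows us to pass from a set which is not too small to almost everything.

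\head{Lemma 3.}{\sl There is $\theta>0$ with the following property. Let $F,F'$ be measurable subsets of a fixed compact subset of $G'$, and let $R\ge1$. If $\gamma F'\cap F=\emptyset$ for all $\gamma\in\Gamma$ with $\|\gamma\|_w\le R$, then $\vol(F)\vol(F')\ll R^{-\theta}$.}

\pf{Proof.}Let $U$ be a compact neighbourhood of $1$ in $G(\Q_w)$. The images $\bar F,\bar F'$ of $F\times U$ and $F'\times U$ in $G(\Q)\backslash G({\mathbb A})$ have measures $\gg\vol(F)$ and $\gg\vol(F')$. If $\bar F'g$ meets $\bar F$ for some $g$ in the support of $\mu^{*j}$, then $\gamma F'$ meets $F$ for some $\gamma\in\Gamma$ with $\|\gamma\|_w\le C^{j+1}$, where $C$ is fixed. Take the largest $j$ with $C^{j+1}\le R$. Then the indicator function of $\bar F'$ is orthogonal to the image under $\mu^{*j}$ of that of $\bar F$. By Theorem C, $\vol(\bar F)\vol(\bar F')$ is exponentially small in $j$.\QED

\head{Lemma 4.}{\sl There is an integer $n_0\ge1$ such that, for $x\in X(\Q_w)$ close enough to the centre $b$ of a chart, the $G(\Q_w)$-orbit of $x$ depends only on the classes of $t_1(x),\dots,t_k(x)$ modulo $n_0$-th powers.}

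\pf{Proof.}If $w=\infty$ take $n_0=2$; the orbits are open, and the signs of the $t_i$ cut out connected sets.

Let $w=p$. The orbit of $x$ is determined by the class in $H^1(\Q_p,H)$ of the fibre of $G\to X$ over $x$. By Kottwitz's theorem ([Ko]; [CT, \S9]), the natural map $H^1(\Q_p,H)\to{\rm Hom}({\rm Pic}\,H_{\Q_p},{\rm Br}\,\Q_p)$ is injective. Each element of the finite group ${\rm Pic}\,H_{\Q_p}$ gives a class in ${\rm Br}\,X_{\Q_p}$ whose value at $x$ is this pairing [CTX, \S2]. So the orbit is determined by the values of finitely many Brauer classes. Let $n_0$ annihilate them.

For $c_1,\dots,c_k\in\Q_p^*$, the covering $t_i=c_is_i^{n_0}$ $(i\le k)$ is smooth. The pull-backs of our classes have trivial residues along the divisors $s_i=0$, and by purity they extend across these divisors. Their values are therefore constant near the point above $b$. It remains to let the $c_i$ run through representatives modulo $n_0$-th powers.\QED

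\section{Proof of Theorem 3}

Throughout, $\delta>0$ is arbitrarily small, and implied constants may depend on it.

\pf{Step 1. Norms and measures.}Fix a continuous norm $|\ |_x$ on $T_{\bar X}(-\log D)$ over $\bar X(\Q_w)$, and use the same notation for the dual norms on forms. The bundle is equivariant, so
\begin{equation}\label{equiv}
|g\xi|_{gx}\asymp|\xi|_x
\end{equation}
for $g$ in a compact subset of $G(\Q_w)$. On a chart put $\beta(x)=(-\log|t_i(x)|_w)_{i\le k}$. Group the terms of the expansion of a fixed regular form $\omega$ according to its finitely many minimal exponents. This gives
\begin{equation}\label{newton}
|\omega|_x\ll\exp(-\nu_{\beta(x)}(\omega)).
\end{equation}
By \eqref{size}, \eqref{sigma} and homogeneity in $\beta$, it follows that
\begin{equation}\label{minL}
\min_{L\in\mathcal L}|\omega_L|_x^{1/d_L}\ll\max(1,\|x\|_w)^\sigma\qquad(x\in X_0).
\end{equation}

For $L\in\mathcal L$ realize the affine variety $G/L$ as a closed orbit $X_L=Gz_L$ in a $\Q$-representation. We choose the coordinates so that $K$ acts integrally, and scale $z_L$ so that the projection $\pi_L:X\to X_L$ is given by polynomials over $\Z$. Let $X_G$ be a point.

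The orbit $Kz_L$ has $\asymp\ell^{jd_L}$ residues modulo $\ell^j$, uniformly in $\ell\notin S$ and $j$. For almost all $\ell$ this follows from Hensel's lemma and the orders of $G({\mathbf F}_\ell)$ and $L({\mathbf F}_\ell)$. For each remaining $\ell$ it holds because the orbit is a compact $\ell$-adic manifold. Hence, for $r\le1$, the set of $g$ in a fixed compact subset of $G'$ for which $gz_L$ is $(q,r)$-close to a given point $y$ has measure
\begin{equation}\label{cell}
\ll Q^{-d_L+\delta}.
\end{equation}
This measure is also $\gg Q^{-d_L-\delta}$ if $y$ stays in a compact subset of $G'z_L$ and the compact set in $G'$ is large enough.

\pf{Step 2. Proof of \eqref{nocover}.}For $T\ge2$ and a constant $C$ put
\[Z_L=\{x\in X(\Q_w):\ \|x\|_w\le CT,\ \ |\omega_L|_x\le CT^{\sigma d_L}\}.\]
By \eqref{minL}, for large $C$ the sets $Z_L$ cover the points of $X_0$ of norm at most $T$. We claim that, for every $C$,
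\begin{equation}\label{image}
\vol\pi_L(Z_L)\ll T^{\sigma d_L+\delta}.
\end{equation}
We may work in one chart, and replace $|\omega_L|_x$ by the largest absolute value of the coefficients of $\omega_L$. The sets $Z_L$ then belong to a semialgebraic family. Over $\R$ and over $\Q_p$, such families admit semialgebraic, piecewise analytic sections, and their finite fibres have bounded size (cf. [SD] for $\Q_p$). Choose in this way $\Sigma\subset Z_L$ which maps bijectively onto $\pi_L(Z_L)$. Then $\vol\pi_L(Z_L)=\int_\Sigma|\omega_L|$. Now $\omega_L$ is a combination, with coefficients $O(T^{\sigma d_L})$, of products of the $dt_i/t_i$ and $dt_j$. The absolute value of each product has integral $O((\log T)^d)$ over $\Sigma$. Indeed, the corresponding coordinate projection has bounded multiplicity almost everywhere, and $|t_i|_w\gg1/T$ for $i\le k$. This proves \eqref{image}.

Consider the points $z\in\Gamma z_0\cap Z_L$; if $w=p$, suppose also that $\|z\|_\infty\ll1$. Let $U\subset G_S$ be a compact neighbourhood of $1$ with $U^{-1}U\cap\Gamma=\{1\}$. Distinct values $\pi_L(z)=\gamma z_L$ give disjoint images of the sets $U\gamma$ in $G_S/(\Gamma\cap L)$, each of measure $\vol(U)$. By \eqref{equiv} and \eqref{image}, with a larger $C$, these images lie over a subset of $G_Sz_L$ of volume $\ll T^{\sigma d_L+\delta}$. The fibres $L_S/(\Gamma\cap L)$ have finite volume, since $L$ has no $\Q$-characters. Hence
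\begin{equation}\label{count}
\#\{\pi_L(z)\}\ll T^{\sigma d_L+\delta}.
\end{equation}
Together with \eqref{cell} this gives
\begin{equation}\label{upper}
m(T;q,r)\ll(TQ)^\delta\sum_{L\in\mathcal L}(T^\sigma/Q)^{d_L}.
\end{equation}

We record a consequence of Lemma 3. Let $F'$ be a subset of a fixed compact set in $G'$. Suppose that for each $g\in F'$ the point $gz_0$ is $(q,c_0r)$-close to a point of $\Gamma z_0$ of $w$-norm $O(T)$. Here $c_0>0$ is a sufficiently small constant if $w=p$, and $c_0=1$ if $w=\infty$. Any $\gamma\in\Gamma$ with $\gamma F'\cap\mathcal C\ne\emptyset$ preserves congruences, and has bounded real norm if $w=p$. Therefore, for a suitable constant $C$,
\begin{equation}\label{boost}
\vol(\mathcal C)-m(CRT;q,r)\ll R^{-\theta}/\vol(F').
\end{equation}
Using the point $z_0$ alone, we may take $T=1$ and $\vol(F')\gg Q^{-d-1}$. So $m(Q^{C'};q,r)\gg1$ for a large constant $C'$ and all large $Q$. By \eqref{upper}, $\sigma>0$. Now \eqref{nocover} follows from \eqref{upper}.

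\pf{Step 3. A region near the boundary.}Fix a chart and a rational $\beta$ at which the maximum in \eqref{sigma} is attained. Write $\nu=\nu_\beta$, and let $\ini(\omega)$ be the sum of the terms of lowest weight in a function or form $\omega$.

For $L\in\mathcal L\cup\{G\}$, let $\Phi_L$ be the field generated over $\Q$ by the $\ini(f\circ\pi_L)$, $f\in\Q[X_L]$. The terms of lowest weight in an algebraic relation over $\Q[X_L]$ give an algebraic relation over $\Phi_L$. Hence $\Phi_H$ has transcendence degree at most $d-d_L$ over $\Phi_L$, where $d_G=0$. As $\Phi_H$ contains $t_1,\dots,t_d$, it is algebraic over $\Q(t_1,\dots,t_d)$. Moreover there are $f_{L,1},\dots,f_{L,d_L}\in\Q[X_L]$ whose initial parts are algebraically independent. By the Jacobian criterion the differentials of these initial parts are independent. Regarding the $f_{L,j}$ as functions on $X$, we get
\begin{equation}\label{jac}
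\nu(df_{L,1}\wedge\dots\wedge df_{L,d_L})=\sum_j\nu(f_{L,j}).
\end{equation}

Consider the finite list consisting of the $\omega_W$ $(W\in\mathcal W)$, the $f_{L,j}$, and the products in \eqref{jac}. The neighbourhood of $b$ given by Lemma 4 meets the open set $X_0$. In it, choose a small compact polydisc $\Theta^+\subset X_0$ on which the initial part of no member of the list vanishes. Let $\Theta$ be a smaller concentric polydisc.

Fix a positive integer $n$ with $n\beta\in n_0\Z^k$. Let $\tau\to0$ through positive reals if $w=\infty$, and through powers of $p$ if $w=p$. Put $T=|\tau|_w^{-n}$. Let $Y$ and $Y^+$ be the images of $\Theta$ and $\Theta^+$ under the map which multiplies $t_i$ by $\tau^{n\beta_i}$ for $i\le k$. By Lemma 4, $Y^+\subset X_0$. For $x\in Y^+$ and large $T$ we have $\|x\|_w\ll T$, and
\begin{equation}\label{asym}
|\omega|_x\asymp T^{-\nu(\omega)},\qquad|d\omega|_x\ll|\omega|_x
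\end{equation}
for every $\omega$ in the list. The second estimate follows from \eqref{newton} and $\nu(d\omega)\ge\nu(\omega)$.

By \eqref{jac} and \eqref{asym}, the forms $df_{L,j}/f_{L,j}$ have norm $\ll1$ on $Y^+$, and their exterior product has norm $\gg1$. Hence the quotient norm on $T_xX/\ker d\pi_L$ satisfies
\begin{equation}\label{quot}
|\zeta|_x\ll\max_j|df_{L,j}(\zeta)/f_{L,j}(x)|_w\qquad(x\in Y^+).
\end{equation}
The connected group $G$ preserves each component of $D$, so $t_i(ux)/t_i(x)$ tends to $1$ uniformly on the chart as $u\to1$, for $i\le k$. Thus $U_0Y\subset Y^+$ for a neighbourhood $U_0$ of $1$ in $G(\Q_w)$ which is independent of $T$.

Put $a(W)=-\nu(\omega_W)$. The measure of $Y$ for $\prod_{i\le k}|dt_i/t_i|\prod_{j>k}|dt_j|$ does not depend on $T$. So its invariant volume is
\begin{equation}\label{volY}
\vol(Y)\asymp T^{a(\h)} .
\end{equation}

\pf{Step 4. Good elements.}Define a chain $\h=W_0\subset W_1\subset\dots\subset W_J=\g$ in $\mathcal W$ by choosing $W_i\supsetneq W_{i-1}$ so as to maximize
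\[\mu_i=\frac{a(W_{i-1})-a(W_i)}{e_i},\qquad e_i=\dim W_i/W_{i-1}.\]
Then $\mu_1\ge\dots\ge\mu_J$ and $\sum e_i\mu_i=a(\h)$.

Identify $\g/\h$ with $T_{z_0}X$. Fix an $O_S$-lattice in it, and a real norm if $w=p$. An element $g\in G(\Q_w)$ with $x=gz_0\in Y$ defines the $w$-adic norm $|\xi|_g=|g\xi|_x$ on $\g/\h$, and hence on its subquotients. Since $\omega_W$ is invariant, $\g/W$ has covolume $\asymp|\omega_W|_x^{-1}\asymp T^{-a(W)}$. Thus, for $W\in\mathcal W$ between $W_{i-1}$ and $W_i$,
\begin{equation}\label{semist}
\cov(W/W_{i-1})\asymp T^{a(W)-a(W_{i-1})}\ge T^{-\mu_i\dim W/W_{i-1}},
\end{equation}
with equality on the right if $W=W_i$.

For a compact set $U\subset G_S$ and a constant $c>0$, call $g$ {\sl good} if

\smallskip
(i) for each $i$, the first minimum of $W_i/W_{i-1}$ for $|\ |_g$ is at least $cT^{-\mu_i}$;

(ii) $g\in U\Gamma$, where $G(\Q_w)$ is regarded as a subgroup of $G_S$.
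\smallskip

\noindent We claim that $U$ and $c$ can be chosen, independently of $T$, so that
\begin{equation}\label{half}
m_H\{h:\ gh\mbox{ is good}\}\ge1/2\qquad\mbox{whenever }gz_0\in Y .
\end{equation}
For (i) we apply Lemma 2 to each $W_i/W_{i-1}$, using \eqref{semist}. For (ii) we apply it to $O_S^N$, with the standard norm composed with $g$. By Mahler's criterion, and because $G_S/\Gamma$ maps properly to the space of lattices, it suffices to show that the $H$-stable subspaces of $\Q^N$ have covolume $\gg1$.

Let $y$ be the primitive integral Pl\"ucker vector of such a subspace. It is fixed by $H$. If $0$ lay in the closure of $Gy$, then by Kempf's theorem [Ke] the stabilizer of $y$ would lie in a proper parabolic $\Q$-subgroup, contrary to (a). So $F(y)\ne0$ for some $F$ in a fixed finite set of non-constant homogeneous $G$-invariant polynomials over $\Z$. Hence
\[1\le\prod_{v\in S}|F(y)|_v\ll\Big(\prod_{v\in S}\|g_vy\|_v\Big)^{\deg F},\]
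and \eqref{half} follows.

\pf{Step 5. The chain comes from subgroups.}The following is a lattice version of the classical argument for the integrability of destabilizing subsheaves (cf. [Mi]). Let $1\le i<J$ and $\mu_i>0$, and put $W=W_i$. The Lie bracket induces a $\Q$-bilinear map
\[B:W/\h\times W/\h\to\g/W .\]
For $\xi,\xi'\in W$, the formula for the differential of an invariant form reduces to
\[d\omega_W(\xi,\xi',\zeta_2,\dots,\zeta_{d_W})=\pm\,\omega_W([\xi,\xi'],\zeta_2,\dots,\zeta_{d_W}),\]
since every other term has $\xi$ or $\xi'$ as an argument. By \eqref{asym}, $B$ has norm $\ll1$ for $|\ |_g$.

Take a good $g$. By (i), \eqref{semist} and Minkowski's second theorem, all successive minima of $W_j/W_{j-1}$ are $\asymp T^{-\mu_j}$. As the $\mu_j$ do not increase, $W/\h$ is spanned by lattice vectors of length $\ll T^{-\mu_i}$, while every non-zero lattice vector of $\g/W$ has length $\gg T^{-\mu_{i+1}}$. On pairs of the former vectors, the values of $B$ lie in a fixed lattice and have length $\ll T^{-2\mu_i}$. Since $2\mu_i>\mu_{i+1}$, they vanish for large $T$. Thus $W$ is a subalgebra.

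Let $\tilde W$ be its algebraic hull. By Chevalley's theorems [B, \S7], $[\tilde W,\tilde W]=[W,W]$, and $W'=\h+[W,W]$ is algebraic. The group $H$ acts trivially on $\tilde W/W'$, so this space has dimension at most $1$ by (b). Hence $W$ equals $W'$ or $\tilde W$, and is the Lie algebra of a group $L_i\in\mathcal L$.

Put $L_0=H$ and $L_J=G$. Let $i$ be the largest index with $\mu_i>0$, or $0$ if there is none. If $i<J$, then $a(W_i)=\sum_{j>i}e_j\mu_j\le0$, whereas $a(W_i)\ge\sigma d_{L_i}>0$ by the choice of $\beta$. So $i=J$, and all the $W_i$ come from subgroups. The inequality $a(W_{J-1})\ge\sigma d_{L_{J-1}}$ now gives
\begin{equation}\label{slopes}
\mu_1\ge\dots\ge\mu_J\ge\sigma .
\end{equation}

\pf{Step 6. Many points.}For each good $g$, and each way of writing $g=u\gamma$ with $u\in U$ and $\gamma\in\Gamma$, form the point $z=\gamma z_0$. Let $\mathcal A$ be the set of these points. Here $u_wz\in Y$, so $\|z\|_w\ll T$. If $w=p$, then $\gamma=u_\infty^{-1}$ is bounded in $G(\R)$. We claim that
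\begin{equation}\label{many}
\#\mathcal A\gg T^{a(\h)} .
\end{equation}

Choose a Borel section $x\mapsto g_x$ of the orbit map over $Y$. Let $\mathcal E\subset G_S$ be the set of good elements $g_xh$ with $x\in Y$ and $h$ in the support of $m_H$. If $w=p$, multiply it by a fixed compact neighbourhood of $1$ in $G(\R)$. By \eqref{volY} and \eqref{half}, $\vol(\mathcal E)\gg T^{a(\h)}$. If two elements of $\mathcal E$ differ on the right by an element of $\Gamma\cap H$, then they have the same $x$, and that element lies in a fixed compact set. So $\mathcal E$ maps to $G_S/(\Gamma\cap H)$ with bounded multiplicity. Its image is covered by $\#\mathcal A$ sets of bounded measure, which proves \eqref{many}.

The group $G(\Q)$ is dense in $G(\Q_w)$. So for each $z\in\mathcal A$ there is $\gamma_0$, in a fixed finite subset of $G(\Q)$, with $\gamma_0u_w^{-1}\in U_0$. After discarding part of $\mathcal A$, without affecting \eqref{many}, we may assume that one $\gamma_0$ serves for all $z$. Then $\gamma_0\mathcal A\subset Y^+$.

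\pf{Step 7. Proof of \eqref{cover}.}Let $Q$ be large, and choose $T$ in Step 3 with $Q^\kappa\le T\ll Q^\kappa$. We claim that the number of $z\in\mathcal A$ which are $(q,r)$-close to a given point is
\begin{equation}\label{few}
\ll T^{a(\h)+2d\delta}Q^{-d}.
\end{equation}

Fix $i$, and write $L=L_{i-1}$ and $L'=L_i$. We shall apply Lemma 1 to $Z=X_L$, the projection $\phi:X_L\to X_{L'}$ and the polynomials $f_{L,j}\circ\gamma_0$. Let $z=\gamma z_0\in\mathcal A$ come from the good element $g$, and let $y=\pi_L(z)$. The vectors $\zeta$ in the definition of $\lambda(y)$ are the $\gamma\zeta_0$, where $\zeta_0\neq0$ lies in a fixed lattice in $W_i/W_{i-1}$. By \eqref{quot} at the point $\gamma_0z$, and by \eqref{equiv},
\[\max_j\left|\frac{d_y(f_{L,j}\circ\gamma_0)(\zeta)}{f_{L,j}(\gamma_0y)}\right|_w\gg|\zeta_0|_g .\]
If $w=p$, then also $\|\zeta\|_\infty\asymp\|\zeta_0\|_\infty$. Hence $\lambda(y)\gg T^{-\mu_i}$ by (i).

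By \eqref{slopes}, $T^{\mu_i+2\delta}/Q\ge T^{2\delta}$. Since $q\le T^\sigma$, only boundedly many primes of this size divide $q$. So we can choose a prime $\ell_i\asymp T^{\mu_i+2\delta}/Q$ which is not in $S$ and does not divide $q$.

Consider the $z\in\mathcal A$ which are close to the given point and have a given image in $X_{L'}$. Their images $y$ in $X_L$ are pairwise $(q,O(r))$-close. Modulo $\ell_i$ they lie in a fibre of $\phi$, which has dimension $e_i$ and bounded degree. So they fall into $O(\ell_i^{e_i})$ classes. Lemma 1, with modulus $q\ell_i$, shows that each class contains $O(1)$ points $y$. Taking $i=J,J-1,\dots,1$ in turn, we obtain at most $O(\prod_i\ell_i^{e_i})$ points $z$. This is \eqref{few}.

Let $F'$ be the set of $g$, in a large fixed compact subset of $G'$, for which $gz_0$ is $(q,c_0r)$-close to a point of $\mathcal A$. By Step 1, each point of $\mathcal A$ contributes a set of measure $\gg Q^{-d-\delta}$. By \eqref{many} and \eqref{few},
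\[\vol(F')\gg T^{-2d\delta}Q^{-\delta}.\]
Now \eqref{boost}, with $R=Q^{\epsilon/2}$ and $\delta$ small in terms of $\epsilon$, gives \eqref{cover}.\QED

\section{Consequences of Theorem 3}

When there is no intermediate subgroup, the box principle on $X$ itself is sharp. Let $n(T)$ be the number of $z\in\Gamma z_0$ with $\|z\|_w\le T$. If $w=p$, we count only the points in a fixed non-empty bounded open subset of $G(\R)z_0$.

\head{Theorem 4.}{\sl If $\mathcal L=\{H\}$, then $n(T)=T^{a+o(1)}$ for some $a>0$, and $\kappa=d/a$.}

\pf{Proof of Theorem 4.}By \eqref{count}, $n(T)\ll T^{\sigma d+\delta}$. By \eqref{cover} and \eqref{cell}, with a suitable $\mathcal C$, we have $n(Q^{\kappa+\epsilon})\gg Q^{d-\delta}$ for large $Q$. So the assertion holds with $a=\sigma d$.\QED

\head{Remark 2.}Theorem 4 applies whenever $H$ is connected and reductive and $\g/\h$ is irreducible over $\Q$. For $X=\SL_n$, with $G=\SL_n\times\SL_n$, one has $a=n^2-n$ (cf. [GGN 1]). So $\SL_n(\Z[1/p])$ approximates almost every point of $\SL_n(\R)$ with exponent exactly $1+1/n$.

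For $X=\SL_n/{\rm SO}_n$ and $w=\infty$, one has $d=(n+2)(n-1)/2$ and $a=n(n-1)/2$ (cf. [DRS]). So almost every matrix $gg^t$, $g\in\SL_n(\Z/q\Z)$, lifts to a positive definite integral matrix of determinant $1$ with entries at most $q^{1+2/n+\epsilon}$.

\bigskip
In the next theorem the isotropy representation may be reducible, and every intermediate field of the number field defined by $f$ gives an intermediate subgroup.

\head{Theorem 5.}{\sl Let $z_0$ be an integral $n\times n$ matrix, $n\ge2$, whose characteristic polynomial $f$ is irreducible, and let $\epsilon>0$. There is $\eta>0$ such that, for all large $q$, all but a proportion $q^{-\eta}$ of the conjugates of $z_0$ under $\SL_n(\Z/q\Z)$ lift to integral matrices with characteristic polynomial $f$ and entries at most $q^{2+\epsilon}$. The exponent $2$ cannot be lowered.}

\pf{Proof of Theorem 5.}Let $G=\SL_n$ act by conjugation; we add a faithful summand to the representation. Then $H$ is an anisotropic maximal torus, so (a) and (b) hold, and $d=n^2-n$. By [EMS 1] there are $O(T^{d/2})$ integral matrices with characteristic polynomial $f$ and entries at most $T$. This gives the last assertion. By Theorem 1, it remains to show that $\sigma\ge1/2$.

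Conjugating the companion matrix of $f$ by ${\rm diag}(T,T^2,\dots,T^n)$, we find points $x=x_T\in X_0$ such that $x/T$ tends to a regular nilpotent matrix $x_\infty$. The maps ${\rm ad}(x/T)$ and their limit all have rank $d$. So every $\xi\in T_xX$ can be written as $[A,x]$ with $\|A\|\ll\|\xi\|/T$. The vector fields coming from $\g$ are logarithmic, whence $|\xi|_x\ll\|\xi\|/T$. The opposite inequality holds by \eqref{size}, because the differential of each coordinate is $\prod t_i^{-n_i}$ times a logarithmic form.

Consider the invariant symplectic form $\Omega([A,x],[A',x])={\rm tr}(x[A,A'])$. It is non-degenerate also on the orbit of $x_\infty$. Therefore
\[|\Omega|_x\ll T,\qquad|\Omega^{d/2}|_x\gg T^{d/2}.\]
Let $L\in\mathcal L$. It is reductive and contains the maximal torus $H$, so its roots come in opposite pairs, and $\Omega$ is non-degenerate on the fibres of $\pi_L$. Hence the invariant form $\omega_L\wedge\Omega^{(d-d_L)/2}$ is a non-zero constant multiple of $\Omega^{d/2}$. It follows that $|\omega_L|_x\gg T^{d_L/2}$ for all $L\in\mathcal L$. Now \eqref{minL} gives $\sigma\ge1/2$.\QED

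\head{Remark 3.}We have not treated stabilizers for which (a) or (b) fails. Condition (b) was used only for the finiteness of $\mathcal W$, and in Step 5 to show that subalgebras containing $\h$ are algebraic.

\head{Remark 4.}The subgroups $L\ne H$ cannot be omitted from \eqref{sigma}, even when $G$ is simple. In Theorem 5 take $f(t)=t^4-2$, and embed $X$ by $z\mapsto(z,(z^2)^{\otimes j})$. The matrices $z^2$ lie on a quotient $G/L$ of dimension $8$. On the integral points of norm at most $T$ they take $O(T^{16/j})$ values, so $\kappa\ge j/2$ by Theorem 1 and \eqref{cell}. On the other hand, $L$ contains a one-parameter unipotent subgroup $1+t\xi$ over $\Z$, with $\xi^2=0$. Conjugating $z_0$ by it leaves $z_0^2$ fixed and produces $\gg T^{1/2}$ points of norm at most $T$. Thus $d/a\le24$, and $\kappa>d/a$ as soon as $j>48$.

\section{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2mm}

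[AB] E. Assing and V. Blomer, {\sl The density conjecture for principal congruence subgroups}, Duke Math. J., 173(2024), 1359--1426.

[AJ] E. Assing and S. Jana, {\sl On the spectral aspect density hypothesis and an application}, arXiv:2504.12150.

[B] A. Borel, {\sl Linear Algebraic Groups}, 2nd ed., Springer, 1991.

[Cl] L. Clozel, {\sl D\'emonstration de la conjecture $\tau$}, Invent. Math., 151(2003), 297--328.

[CT] J.-L. Colliot-Th\'el\`ene, {\sl R\'esolutions flasques des groupes lin\'eaires connexes}, J. Reine Angew. Math., 618(2008), 77--133.

[CTX] J.-L. Colliot-Th\'el\`ene and F. Xu, {\sl Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms}, Compositio Math., 145(2009), 309--363.

[DRS] W. Duke, Z. Rudnick and P. Sarnak, {\sl Density of integer points on affine homogeneous varieties}, Duke Math. J., 71(1993), 143--179.

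[EMM] A. Eskin, G. Margulis and S. Mozes, {\sl Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math., 147(1998), 93--141.

[EMS 1] A. Eskin, S. Mozes and N. Shah, {\sl Unipotent flows and counting lattice points on homogeneous varieties}, Ann. of Math., 143(1996), 253--299.

[EMS 2] A. Eskin, S. Mozes and N. Shah, {\sl Non-divergence of translates of certain algebraic measures}, Geom. Funct. Anal., 7(1997), 48--80.

[GGN 1] A. Ghosh, A. Gorodnik and A. Nevo, {\sl Diophantine approximation and automorphic spectrum}, Int. Math. Res. Not. (2013), 5002--5058.

[GGN 2] A. Ghosh, A. Gorodnik and A. Nevo, {\sl Diophantine approximation exponents on homogeneous varieties}, Contemp. Math., 631(2015), 181--200.

[GK] K. Golubev and A. Kamber, {\sl On Sarnak's density conjecture and its applications}, Forum Math. Sigma, 11(2023).

[JK 1] S. Jana and A. Kamber, {\sl Optimal Diophantine exponents for ${\rm SL}(n)$}, arXiv:2211.05106.

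[JK 2] S. Jana and A. Kamber, {\sl On the local $L^2$-bound of the Eisenstein series}, Forum Math. Sigma, 12(2024).

[Ke] G. Kempf, {\sl Instability in invariant theory}, Ann. of Math., 108(1978), 299--316.

[Kl] D. Kleinbock, {\sl An extension of quantitative nondivergence and applications to Diophantine exponents}, Trans. Amer. Math. Soc., 360(2008), 6497--6523.

[KM] D. Kleinbock and G. Margulis, {\sl Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math., 148(1998), 339--360.

[KT] D. Kleinbock and G. Tomanov, {\sl Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation}, Comment. Math. Helv., 82(2007), 519--581.

[Ko] R. Kottwitz, {\sl Stable trace formula: elliptic singular terms}, Math. Ann., 275(1986), 365--399.

[McK] D. McKinnon, {\sl Vojta's conjecture implies the Batyrev--Manin conjecture for K3 surfaces}, Bull. London Math. Soc., 43(2011), 1111--1118.

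[Mi] Y. Miyaoka, {\sl Deformations of a morphism along a foliation and applications}, Proc. Symp. Pure Math., 46(1987), 245--268.

[OAI] OpenAI, {\sl Vojta's conjecture and strong Bombieri--Lang}, preprint, 11 December 2026.

[Pa] H. Pasten, {\sl Arithmetic derivatives through geometry of numbers}, Canad. Math. Bull., 65(2022), 906--923.

[Pe] E. Peyre, {\sl Libert\'e et accumulation}, Doc. Math., 22(2017), 1615--1659.

[PR] V. Platonov and A. Rapinchuk, {\sl Algebraic Groups and Number Theory}, Academic Press, 1994.

[Sa] P. Sarnak, {\sl Letter to S. D. Miller and N. T. Sardari on optimal strong approximation}, 2015.

[SD] P. Scowcroft and L. van den Dries, {\sl On the structure of semialgebraic sets over $p$-adic fields}, J. Symbolic Logic, 53(1988), 1138--1164.

[TTT] R. Takloo-Bighash, S. Tanimoto and Y. Tschinkel, {\sl Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

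[V] P. Vojta, {\sl Diophantine Approximations and Value Distribution Theory}, Lecture Notes in Math. 1239, Springer, 1987.

}
\end{document}
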